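# Planar polynomials of small degree in characteristic at least five

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the exceptional planar polynomials in every characteristic $p\ge5$: up to equivalence they are the monomials $x^{p^k+1}$. The same holds for every planar polynomial of degree $d$ over $\mathbb F_q$ with $q\ge 9d^{13/3}$. In particular, the Dembowski–Ostrom conjecture holds in this range. The proof reads planarity over one field as a certificate that an Airy sheaf has finite monodromy.

## 1. Introduction

Let $q=p^n$ be odd. A polynomial $f\in\mathbb F_q[x]$ is *planar* on $\mathbb F_q$ if $x\mapsto f(x+t)-f(x)$ is bijective for every $t\ne0$. It is *exceptional planar* if it is planar on infinitely many finite extensions. Polynomials $\sum c_ix^{p^i}$ are called *additive*, and polynomials $\sum c_{ij}x^{p^i+p^j}$ are called *quadratic*.

Dembowski and Ostrom [DO] conjectured that every planar function is quadratic up to additive and constant terms. This is true for $q=p$ (Gluck, Hiramine, Rónyai–Szőnyi), false for $p=3$ [CoM], and open for $p\ge5$. Beierle and Beyne [BB] proved a general bound on the algebraic degree.

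To my knowledge, the best previous results on exceptional planar polynomials of degree $d$ are these.

* Leducq [Le] and Zieve [Z] classified the monomials.
* Zieve settled the case $d\not\equiv0,1 \pmod p$ (see [CSZ]).
* For $d\equiv1\pmod p$, Caullery, Schmidt and Zhou [CSZ] showed that $d=p^k+1$ and that the second largest exponent is $0$ or $1$ modulo $p$.
* Bartoli and Schmidt [BS] solved the analogous problem in characteristic two, where planarity is defined differently.

Thus the case $d\equiv1\pmod p$ was incomplete and the case $p\mid d$ was open. We settle the problem for all $p\ge5$.

**Theorem 1.** *Let $p\ge5$ and $q=p^n$, and let $f\in\mathbb F_q[x]$ have degree $d$. The following are equivalent.*

(a) *$f$ is exceptional planar.*

(b) *There are additive $L,M,R\in\mathbb F_q[x]$, a constant $c$ and an integer $k\ge0$ such that*
$$f(x)=L\big(M(x)^{p^k+1}\big)+R(x)+c,$$
*where $L$ and $M$ permute $\mathbb F_q$ and $n/\gcd(n,k)$ is odd.*

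*If $q\ge9d^{13/3}$, they are also equivalent to:*

(c) *$f$ is planar on $\mathbb F_q$.*

Characteristic three has further examples and is not treated here.

**Method.** The starting point is the idea of Rojas-León [RL], which builds on a criterion of Katz. A pointwise condition on Frobenius, checked on fields of bounded size, is an identity between trace functions. It therefore propagates to larger fields, and then integrality forces finite monodromy.

Planarity is such an identity for Airy sheaves, the first example in [RL]. It says that the sums $\sum_x\psi(af(x)+bx)$, $a\neq0$, have absolute value exactly $\sqrt q$. It holds only on one Frobenius coset, so we prove a one-coset version of the principle (Lemma 4 and Proposition 8). We combine this with the following rigidity theorem, in which $\mathrm{FT}$ denotes the $\ell$-adic Fourier transform.

**Theorem 2.** *Let $p\ge5$. Let $\mathcal L$ be a lisse rank one sheaf of finite order on $\mathbb A^1_{\overline{\mathbb F}_p}$ with Swan conductor $p^K+1$, where $K\ge0$. If $\mathrm{FT}(\mathcal L)$ has finite monodromy, then $\mathcal L\cong\mathcal L_{\psi(Q(x)+cx)}$ with $Q$ quadratic.*

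Earlier classifications of finite monodromy concern monomials, families with independently varying coefficients, binomials and Belyi polynomials [KT, GR]. Theorem 2 reduces Theorem 1 to quadratic $f$, which we treat through the Galois group of $f(x)-u$.

**Quoted results.** Besides standard facts on finite groups and $\ell$-adic sheaves, we use the following. The last three rest on the classification of finite simple groups. A polynomial is *exceptional* if it permutes infinitely many finite extensions.

* **(R1)** [CM, Theorem 5.2] An absolutely irreducible polynomial of degree $\delta$ in three variables over $\mathbb F_q$ has at least $q^2-\delta^2q^{3/2}-5\delta^{13/3}q$ zeros in $\mathbb F_q^3$.
* **(R2)** [Le, Z] If $p\ge5$ and $x^d$ is exceptional planar, then $d=p^\alpha+p^\beta$.
* **(R3)** [FGS]; see [GZ, Theorem 1.2]. For $p\ge5$, the geometric monodromy group of a separable indecomposable exceptional polynomial is either cyclic or dihedral of odd prime degree $\ne p$, or an affine group of degree $p^a$ containing the translations.
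* **(R4)** [BG, Corollary 2] Suppose a nonidentity element of a finite primitive group fixes a proportion greater than $1/\sqrt3$ of the points. Then the group lies between $\mathrm{Alt}(N)^l$ and $\mathrm{Sym}(N)\wr \mathrm{Sym}(l)$, acting on $l$-tuples of subsets of a fixed size.
* **(R5)** [KL, Theorems 5.1.4 and 5.3.9] Suppose $p\ge5$ divides the order of the Schur multiplier of a nonabelian simple group $S$. Then $S=\mathrm{PSL}_\nu(r)$ with $p\mid\gcd(\nu,r-1)$, or $S=\mathrm{PSU}_\nu(r)$ with $p\mid\gcd(\nu,r+1)$. By the Landazuri–Seitz bounds, its nontrivial projective representations in characteristic zero have dimension at least $r^{\nu-1}/2$.

## 2. Frobenius cosets

Write $\mathrm{fix}(\gamma)$ for the number of fixed points of a permutation. If $\gamma$ normalizes a finite permutation group $H$, then
$$\frac1{|H|}\sum_{h\in H}\mathrm{fix}(\gamma h)=\#\{H\text{-orbits stabilized by }\gamma\}.\tag{1}$$

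Let $\Phi\in\mathbb F_q[x,t]$ satisfy $\partial\Phi/\partial x\ne0$; the variable $t$ may be absent. Let $\Omega$ be the set of roots of $\Phi(x,t)=u$ over $\mathbb F_q(t,u)$. Let $A$ and $G$ be the arithmetic and geometric Galois groups, and let $\sigma G\subseteq A$ be the Frobenius coset. The group $G$ is transitive on $\Omega$.

Let $X$ be the normalization of the $(t,u)$-plane in $\mathbb F_q(x,t)$. By Zariski's main theorem, the points $(x,t)$ with $\Phi(\cdot,t)$ nonconstant form an open subset of $X$. Let $y$ be an $\mathbb F_{q^m}$-point of the plane, with inertia group $I\le G$ and Frobenius element $\gamma\in\sigma^mG$. The geometric points of $X_y$ correspond to the $I$-orbits on $\Omega$, so
$$\#X_y(\mathbb F_{q^m})=\frac1{|I|}\sum_{\iota\in I}\mathrm{fix}(\gamma\iota).\tag{2}$$

By Chebotarev's theorem, for large $m$ every element of $\sigma^mG$ is a Frobenius element at an unramified point with $t\neq0$. In particular, a separable polynomial is exceptional if and only if $\mathrm{fix}=1$ on $\sigma G$. By (1), this says that the diagonal is the only $\sigma$-stable $G$-orbit on $\Omega^2$.

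The next lemma adapts Lenstra's proof that exceptional covers are bijective (see [GTZ]). It holds in every characteristic.

**Lemma 3 (specialization).** *Let $\Phi\in\mathbb F_q[x,t]$ with $\Phi(x,0)$ nonconstant. Suppose that for infinitely many $m$, the map $\Phi(\cdot,t)$ is at most $b$-to-one on $\mathbb F_{q^m}$ for all $t\in\mathbb F_{q^m}^*$. Then so is $\Phi(\cdot,0)$, for all large such $m$.*

*Proof.* Replacing $x^p$ by $x$ as often as possible, we may assume $\partial\Phi/\partial x\neq0$. Chebotarev's theorem gives $\mathrm{fix}\le b$ on $\sigma^mG$. Now apply (2) at the points with $t=0$. ∎

From now on $p\ge5$. Call $f$ *persistently planar* if, for some $m_0$, it is planar on $\mathbb F_{q^m}$ for all $m\equiv1\pmod {m_0}$. Deleting additive and constant terms does not affect planarity.

**Lemma 4 (propagation).** *If $f$ has degree $d$, is planar on $\mathbb F_q$, and $q\ge9d^{13/3}$, then $f$ is persistently planar.*

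*Proof.* Delete the additive and constant terms and replace $x^p$ by $x$ as often as possible. Then $f'$ is nonconstant. Put $\Phi=f(x+t)-f(x)$.

Every $\mathbb F_q$-zero of $\Phi(x,t)-\Phi(y,t)$ satisfies $t(x-y)=0$. Suppose this polynomial had an absolutely irreducible factor over $\mathbb F_q$ other than $t$ and $x-y$. By (R1), that factor would have at least $q^2/9>2dq$ zeros. At most $2dq$ of them satisfy $t(x-y)=0$, a contradiction.

So the diagonal is the only $\sigma$-stable orbit on $\Omega^2$. By (1), both $\mathrm{fix}$ and $\mathrm{fix}^2$ have mean $1$ on $\sigma G$, and hence $\mathrm{fix}=1$ there. By (2), if $m\equiv1\pmod{|A/G|}$, then $\Phi(\cdot,t)$ is injective on $\mathbb F_{q^m}$ whenever it is nonconstant.

The finitely many $t\ne0$ for which it is constant lie outside $\mathbb F_q$. They lie outside $\mathbb F_{q^m}$ when $m\equiv1$ modulo their degrees. ∎

We need two lemmas on exceptional polynomials. Fan's recent preprint [F] gives a full classification of these, but we do not rely on it.

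**Lemma 5.** *Let $h$ be separable, indecomposable and exceptional, of degree greater than $1$.*

(a) *A nonidentity element of its geometric monodromy group $G$ fixes at most a third of the roots.*

(b) *If $h'$ is constant, then $h-h(0)$ is additive.*

*Proof.* Part (a) is immediate from (R3).

In (b) we have $p\mid\deg h$. By (R3), the primitive group $A$ is affine, with translation group $V\le G$. Write $G=V\rtimes G_0$. By Clifford's theorem, the character group $V^*$ is a semisimple $G_0$-module.

Let $C\to\mathbb P^1$ be the geometric Galois closure. Take $1\ne\chi\in V^*$, with stabilizer $G_\chi\le G_0$, and extend $\chi$ to $VG_\chi$ trivially on $G_\chi$. This defines a nontrivial rank one sheaf on an open subset of $Y=C/VG_\chi$.

The representation $\mathrm{Ind}_{VG_\chi}^G\chi$ is a nontrivial constituent of the permutation representation. The source of $h$ has genus zero, so the middle extension of our sheaf to $Y$ has $H^1=0$. The inertia group $I_\infty$ is transitive on the roots, so the sheaf is ramified at each of the $N$ points of $Y$ above $\infty$. This ramification is wild, since $\chi$ has order $p$. The Euler–Poincaré formula gives
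$$2-2g(Y)=\sum_{y\text{ ramified}}(1+\mathrm{Swan}_y)\ge2N.$$
Thus $N=1$. In other words, $I_\infty$ is transitive on every $G_0$-orbit in $V^*$.

In each irreducible summand of $V^*$, the wild inertia group fixes some $\chi\ne1$. Being normal in $I_\infty$, it fixes the whole orbit of $\chi$, hence the whole summand. So the $G_0$-cover $C/V\to\mathbb P^1$ is tame at $\infty$. It is unramified elsewhere, and therefore trivial. Hence $h$ is geometrically the quotient by a $p$-group fixing $\infty$, that is, by a group of translations. ∎

**Lemma 6.** *Let $h$ be exceptional with $h(0)=0$. Suppose that $h'$ is a nonzero monomial and that the exponents of $h$ have greatest common divisor $1$. Then $h'(0)\ne0$.*

*Proof.* Suppose $0$ is a root of multiplicity $\mu\ge2$. All other roots are simple. Write $h=F\circ h_1$ with $h_1$ indecomposable of degree greater than $1$ and $h_1(0)=0$. Then $h_1$ is separable and exceptional. It is not a monomial, so it has a nonzero root, and therefore $F'(0)\ne0$.

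The inertia group of $h_1$ over $0$ is thus transitive on $\mu$ roots and fixes the others, of which there is at least one. Lemma 5(a) gives $\mu\ge\frac23\deg h_1$. So some off-diagonal $G$-orbit contains more than half of all pairs of roots. It must be $\sigma$-stable, contradicting exceptionality. ∎

## 3. The Newton polygon

In Sections 3 and 4, $f=\sum c_ex^e$ is persistently planar of degree $d$ and has no additive or constant terms. Write each exponent of $f$ as $e=p^{v(e)}e'$ with $p\nmid e'$. Then $e'\geq2$.

**Proposition 7.** *The largest $e'$ has the form $p^K+1$.*

*Proof.* Put $\Delta(x,t)=f(x+t)-f(x)-f(t)$. Give $x$ weight $1$ and $t$ a rational weight $w=a/b$, with $b>0$. Let $h_w(x)$ be the part of $\Delta$ of largest weight, evaluated at $t=1$. For a suitable integer $N$, the expression $\epsilon^N\Delta(\epsilon^{-b}x,\epsilon^{-a})$ is a polynomial whose value at $\epsilon=0$ is $h_w$. By Lemma 3, $h_w$ is exceptional whenever it is nonconstant.

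For $w=1$ we get $h_1=c_d((x+1)^d-x^d-1)$. So $x^d$ is exceptional planar, and (R2) gives $d=p^\alpha+p^\beta$ with $\alpha\le\beta$.

For $w<1$, the heaviest term contributed by $c_ex^e$ is $c_ee'\,t^{p^{v(e)}}x^{e-p^{v(e)}}$. So we must maximize $wX+Y$ on the points
$$(X,Y)=(p^{v(e)},\,e-p^{v(e)}).$$
As $w$ decreases from $1$, the maximizing vertex starts at $(p^\alpha,p^\beta)$ and moves left along the upper convex hull. We show that every vertex of this chain has ordinate a power of $p$.

Consider an edge of weight $w$ from $(p^i,p^j)$ to $(p^{i'},m)$, with $i'<i$. If $w=0$, then $m=p^j$. Otherwise the exponents of $h_w$ are among the distinct numbers
$$m_\nu=p^j+w(p^i-p^\nu),\qquad i'\le\nu\le i,$$
and both $m_i=p^j$ and $m_{i'}=m$ occur. The greatest common divisor of the exponents is a power $p^s$ with $s\le j$. Write $h_w=h(x^{p^s})$; then $h$ is exceptional.

* If $s=j$, then $m\ge2p^j$.
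* Suppose $s<j$. For $\nu<i$, the $p$-adic valuation of $m_\nu-p^j$ increases strictly with $\nu$. Hence $m$ is the only exponent of $h_w$ not divisible by $p^{s+1}$. So $h'$ is a monomial, and Lemma 6 gives $m=p^s<p^j$.

An edge with $w>0$ has $m>p^j$, so it is of the first kind. The first such edge would start at $(p^\alpha,p^\beta)$ and give $2p^\beta\le m<d$, which is false. An edge with $w<0$ has $m<p^j$, so it is of the second kind. This proves the claim.

Finally, put $\rho=\max(e'-1)=\max Y/X$. Taking $w=-\rho$ shows that this maximum is attained at a vertex of the chain. So the integer $\rho$ is a power of $p$. ∎

## 4. Finite monodromy forces $f$ to be quadratic

Fix a nontrivial character $\psi$ of $\mathbb F_p$ and extend it to finite fields by the trace. Let $\mathcal L$ be a lisse rank one sheaf on $\mathbb A^1$ with Swan conductor $D+1\ge2$. The *Airy sheaf* $\mathrm{FT}(\mathcal L)$ is lisse on $\mathbb A^1$ and geometrically irreducible of rank $D$, and all its slopes at infinity equal $1+1/D$ [K, Chapter 7; Š].

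For $a\ne0$, the polynomial $af$ is Artin–Schreier equivalent to
$$g(x)=\sum_{p\nmid j}\Big(\sum_v(ac_{jp^v})^{1/p^v}\Big)x^j .$$
Replace $q$ by $q^m$ for a large $m\equiv1\pmod{m_0}$. We can then choose $a\in\mathbb F_q^*$ so that every $e'$ occurs in $g$. By Proposition 7, $\deg g=p^K+1$.

**Proposition 8.** *The sheaf $\mathrm{FT}(\mathcal L_{\psi(g)})$ has finite geometric monodromy.*

*Proof.* Let $\mathfrak g\in\mathbb Z[\zeta_p]$ be the quadratic Gauss sum of $\mathbb F_q$. Let $\rho$ be the monodromy representation twisted by $\mathfrak g^{-\deg}$. Its Frobenius trace at $b\in\mathbb F_{q^m}$ is $-S/\mathfrak g^m$, where
$$S=\sum_{x\in\mathbb F_{q^m}}\psi(af(x)+bx).$$
For $m\equiv1\pmod{m_0}$, planarity gives
$$S\bar S=\sum_t\psi(bt)\sum_x\psi\big(a(f(x+t)-f(x))\big)=q^m.$$
There is only one prime of $\mathbb Z[\zeta_p]$ above $p$. So $S/\mathfrak g^m$ is an algebraic integer whose conjugates all have modulus $1$. It therefore lies in $\mu_{2p}$.

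By Chebotarev's theorem and continuity, $\operatorname{tr}\rho$ takes values in $\mu_{2p}$ on all elements of $\pi_1$ of degree $1$ modulo $m_0$. Let $\gamma$ be the image of one such element, and let $G$ be the image of the geometric fundamental group. By irreducibility, $G$ contains a basis $g_1,\dots,g_{D^2}$ of the matrix algebra. The map $h\mapsto(\operatorname{tr}(\gamma hg_i))_i$ injects $G$ into $\mu_{2p}^{D^2}$. ∎

By Theorem 2 and the uniqueness of Artin–Schreier reduced forms, every $e'$ has the form $p^i+1$. **So $f$ is quadratic.**

It remains to prove Theorem 2. The use of Artin–Schreier induction follows Šuch [Š], and the use of slopes to exclude small representations follows Katz and Tiep [KT].

*Proof of Theorem 2.* Put $D=p^K$ and induct on $K$. If $K=0$, the Swan conductor is $2<p$, so $\mathcal L=\mathcal L_{\psi(c_2x^2+c_1x)}$. Let $K\ge1$. Write $V=\mathrm{FT}(\mathcal L)$, let $G$ be its monodromy group, and let $Z\le G$ be the subgroup of scalars.

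**Step 1. Every irreducible representation $U$ of $G/Z$ of dimension at most $D$ is a sheaf $\mathcal L_{\psi(cb)}$ on the $b$-line.**

The inertia group $I\le G$ at infinity is irreducible on $V$, since the slope has denominator $D$. Let $P$ be its wild subgroup. The number of irreducible $P$-constituents of $V$ divides both $D$ and $|I/P|$. So $P$ is irreducible too.

The last nontrivial ramification group $I^{1+1/D}$ is central in $P$, hence scalar. So all slopes of $U$ are less than $1+1/D$. A slope times its multiplicity is an integer, and $\dim U\le D$. Hence all slopes of $U$ are at most $1$.

Consequently $\chi_c(\mathbb A^1,U\otimes\mathcal L_{\psi(cb)})\ge0$ for all $c$. If $U$ were not of the stated form, each of these twists would have $H^0_c=H^2_c=0$, and so $H^1_c=0$. Then $\mathrm{FT}(U)=0$, which is impossible.

**Step 2. The representation $V$ is imprimitive.**

Suppose it is primitive. Then normal subgroups act isotypically, and abelian normal subgroups are scalar. Let $H/Z$ be a minimal normal subgroup of $G/Z$.

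First suppose $H/Z$ is abelian. We have $Z(H)=Z$, and an irreducible constituent $\theta$ of $V|_H$ satisfies $\theta(1)^2=|H/Z|$. Thus $H/Z\cong\mathbb F_p^{2a}$ with $1<p^a\le D$. Conjugation preserves the commutator pairing and gives a map $G/Z\to\mathrm{Sp}_{2a}(p)$.

The Weil representation of $\mathrm{Sp}_{2a}(p)$ is faithful of dimension $p^a$. By Step 1, the image of $G$ is therefore a $p$-group. A $p$-group cannot act irreducibly on $\mathbb F_p^{2a}$, which contradicts minimality.

So $H/Z\cong S^l$ with $S$ nonabelian simple. Then $E=[H,H]$ is a central product of quasisimple covers $E_1,\dots,E_l$ of $S$. The irreducible constituent of $V|_E$ is a tensor product $W_1\otimes\dots\otimes W_l$ whose dimension is a power of $p$ greater than $1$. Hence $p$ divides $|E|$.

Let $P^*\supseteq P$ be a Sylow $p$-subgroup of $G$. Its nontrivial normal subgroup $P^*\cap E$ meets $Z(P^*)$ nontrivially, and $Z(P^*)$ is scalar. So $p$ divides $|Z(E)|$, and hence the order of the Schur multiplier of $S$. Thus $S$ is as in (R5), with $\nu\ge5$ and $r\ge4$.

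The span of $E_i$ in $\mathrm{End}(V)$ is a copy of $\mathrm{End}(W_i)$. The trace-zero parts of these algebras are linearly independent and are permuted by $P$. Let $P_1\le P$ be the stabilizer of the first. A nonzero $P_1$-invariant in it would give, on summing over $P/P_1$, a nonscalar $P$-invariant in $\mathrm{End}(V)$. This is impossible. So the image of $P_1$ in $\mathrm{Aut}(E_1)\le\mathrm{Aut}(S)$ acts projectively irreducibly on $W_1$. It follows that
$$r^{2\nu-2}/4\le(\dim W_1)^2\le|\mathrm{Aut}(S)|_p .$$
The order formula, together with $(\nu!)_p\le p^{(\nu-1)/(p-1)}<(3/2)^{\nu-1}$, gives
$$|\mathrm{Aut}(S)|_p\le(r+1)^{\nu-1}(\nu!)_p\log_2r\le(2r)^{\nu-1}\,r/2 .$$
Therefore $(r/2)^{\nu-1}\le2r$. This is false for $\nu\ge5$ and $r\ge4$.

**Step 3. Descent.**

By Step 2, $V$ is induced from a proper subgroup $G_1\supseteq Z$ of index at most $D$. By Step 1, a nontrivial constituent of $\mathrm{Ind}_{G_1}^G1$ is some $\mathcal L_{\psi(cb)}$ with $c\ne0$. It is trivial on $G_1$, so $V\otimes\mathcal L_{\psi(cb)}\cong V$.

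By Fourier inversion, $\mathcal L$ is invariant under translation by $c$. Put $M=x^p-c^{p-1}x$. The cover $M$ is cyclic, so $\mathcal L=M^*\mathcal L'$ with $\mathcal L'$ lisse of rank one and finite order.

We have $\mathrm{Swan}(\mathcal L')\ge2$, since otherwise $\mathrm{Swan}(\mathcal L)\le1$. The sheaf $M_*\mathcal L$ is a sum of $p$ twists of $\mathcal L'$ by sheaves $\mathcal L_{\psi(\lambda y)}$, one of them trivial. Comparing dimensions of $H^1_c$ gives $\mathrm{Swan}(\mathcal L')=1+D/p$.

The polynomial $b^pM(x)$ is Artin–Schreier equivalent to $(b-c^{p-1}b^p)x$. So the pullback of $\mathrm{FT}(M_*\mathcal L)$ by $b\mapsto b^p$ is a pullback of $V$. Hence the summand $\mathrm{FT}(\mathcal L')$ has finite monodromy. By induction $\mathcal L'$ has the required form, and so does $M^*\mathcal L'$. ∎

## 5. Quadratic planar polynomials

We first need a lemma on characters.

**Lemma 9.** *Let $N\ge6$, and let $T=\mathrm{Alt}(N)^l$ be normal in a finite group $\langle T,\gamma\rangle$, with $\gamma$ acting through $\mathrm{Sym}(N)\wr\mathrm{Sym}(l)$. If a character $\varepsilon$ of $\langle T,\gamma\rangle$ has modulus $1$ on $\gamma T$, then $\varepsilon|_T$ contains the trivial character.*

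*Proof.* The following observation holds for any normal subgroup $T$ of a finite group $\langle T,\gamma\rangle$. Choose an extension $\tilde\theta$ of each $\gamma$-stable irreducible character $\theta$ of $T$. These extensions are orthonormal on $\gamma T$. On this coset $\varepsilon=\sum c_\theta\tilde\theta$, where $\theta$ runs over the $\gamma$-stable constituents of $\varepsilon|_T$ and the $c_\theta$ are cyclotomic integers. We have $\sum|c_\theta|^2=1$, and the same holds after any Galois conjugation. Taking norms shows that exactly one $c_\theta$ is nonzero, and that it has modulus $1$.

Now suppose that this $\theta=\theta_1\otimes\dots\otimes\theta_l$ is nontrivial. Up to a root of unity, $\tilde\theta(\gamma t)$ is a product over the cycles of $\gamma$ on the $l$ factors. Each factor of this product is an extension of some $\theta_i$, evaluated at the corresponding cycle product. As $t$ varies, the cycle products range independently over cosets of $\mathrm{Alt}(N)$ in $\mathrm{Sym}(N)$. So each factor has constant modulus, which equals $1$ by orthonormality.

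For a nontrivial $\theta_i$, the coset cannot be $\mathrm{Alt}(N)$, because $\theta_i(1)>1$. We obtain a nonlinear irreducible character $\chi$ of $\mathrm{Sym}(N)$ whose values on odd permutations are $\pm1$. Its mean on them is zero, so each sign occurs on exactly half of them.

For odd $\pi$, apply the observation to the coset $\pi\,\mathrm{Alt}(\mathrm{Fix}\,\pi)$. It shows that $c\mapsto\chi(\pi c)/\chi(\pi)$ is a linear character of $\mathrm{Alt}(\mathrm{Fix}\,\pi)$. Its values are $\pm1$, so it is trivial. Hence $\chi(\pi)=a_j$ whenever the odd permutation $\pi$ has a cycle of even length $j$, where $a_j$ is the value of $\chi$ on a $j$-cycle.

The cycle type $(j,2,2)$ shows that $a_j=a_2$ for even $j\le N-4$. Let $J\ge6$ be the even member of $\{N-1,N\}$. Only $a_J$ and $a_{J-2}$ can differ from $a_2$. The odd permutations with a cycle of length $J$, respectively $J-2$, form disjoint sets of proportions $2/J$ and $1/(J-2)$. Neither of these numbers, nor their sum, equals $1/2$. This is a contradiction. ∎

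**Proposition 10.** *A persistently planar quadratic $f\in\mathbb F_q[x]$ equals $L(M^{p^k+1})$ for some additive $L,M\in\mathbb F_q[x]$ and some $k\ge0$.*

*Proof.* Put $B(s,t)=f(s+t)-f(s)-f(t)$. That $f$ is quadratic means that $B$ is biadditive and $2f(x)=B(x,x)$. Planarity means that $B$ has no rational zero with $st\ne0$. By Weil's bound, $B$ has no absolutely irreducible factor over $\mathbb F_q$ other than $s$ and $t$.

We induct on $d=\deg f$, making two reductions.

* Let $M=\prod(x-t_0)$, where $t_0$ runs over the finite group of elements of $\overline{\mathbb F}_q$ with $B(\cdot,t_0)=0$. Then $f(x+t_0)=f(x)$, so $f=f_1(M)$. Here $f_1$ is quadratic. It is persistently planar, because $M$ permutes every field on which $f$ is planar.
* Suppose $f=L(f_1)$ over $\mathbb F_q$, with $L$ additive and $f_1(0)=0$. The identities saying that $f_1$ is quadratic hold after applying $L$. They therefore hold up to constants, and these vanish on evaluating at $0$. So $f_1$ is quadratic, and it is clearly persistently planar.

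We may thus assume that $B(\cdot,t_0)\ne0$ for all $t_0\ne0$, and that $f$ has no additive left factor of degree greater than $1$. In particular $f'\ne0$. We show that $f=cx^{P+1}$, where $P=\deg_sB$ is a power of $p$. This is clear for $P=1$, so let $P>1$. Note that $d>P$.

**Case 1: the monomial $s^Pt$ occurs in $B$.**

The coefficient $\alpha(t)$ of $s^P$ is then a separable additive polynomial. Suppose it has a root $t_0\ne0$. The polynomial $B(s,t_0)$ is nonzero, of some degree $P'\le P/p$. The Newton polygon of $B$ over $\overline{\mathbb F}_q((t-t_0))$ has a segment of length $P-P'$ and height $1$.

So $B$ has an absolutely irreducible factor of degree at least $P-P'>P/2$ in $s$. Such a factor is unique up to scalars, hence defined over $\mathbb F_q$. This is a contradiction. Therefore $\alpha=ct$, and by symmetry
$$B=c(s^Pt+st^P)+(\text{terms of total degree at most }2P/p).$$

We finish with the degree-gap argument of Delgado and Janwa (see [CSZ]). Write $B/(st)=UW$ with $U$ absolutely irreducible. Since $U$ has a distinct Galois conjugate, $\deg U\le(P-1)/2$. This is less than the gap $\kappa=P+1-2P/p$.

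Let $U_j$ and $W_j$ be the homogeneous parts lying $j$ degrees below the top. The forms $U_0$ and $W_0$ are coprime, since $s^{P-1}+t^{P-1}$ is squarefree. By induction on $j$, for $1\le j<\kappa$ we have $U_0W_j+U_jW_0=0$, and hence $U_j=W_j=0$. So $U$ is homogeneous. This holds for every factor, so $B$ is homogeneous and $f=cx^{P+1}$.

**Case 2: the monomial $s^Pt$ does not occur.** We derive a contradiction.

The derivative $f'(x)$ is the coefficient of $s$ in $B(s,x)$. It is additive of degree at most $P/p$. Its roots all have the same multiplicity $p^j$, and the ramification index of $f$ at each of them is at most $p^j+1\le2p^j$. So these indices sum to at most $2P/p<2d/5$. Let $\Omega,A,G,\sigma$ be attached to $f(x)=u$. We have shown:

$(*)$ *Every element of an inertia group over a finite point fixes more than $3/5$ of $\Omega$.*

Since $2(f(x)-f(y))=B(x+y,x-y)$, planarity says that $f(x)=f(y)$ holds exactly for $y=\pm x$. Thus $\mathrm{fix}_\Omega\in\{0,2\}$ on $\sigma G$.

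Let $K$ be maximal among the intransitive normal subgroups of $A$ contained in $G$. Let $\Lambda$ be the set of $K$-orbits, and let $\Sigma$ be a primitive quotient of the $A$-set $\Lambda$ with $|\Sigma|>1$. By maximality, the kernel of $G$ on $\Sigma$ is $K$. Statement $(*)$ remains true on $\Sigma$.

By (1), $\mathrm{fix}_\Lambda(\gamma)$ is the mean of $\mathrm{fix}_\Omega$ on $\gamma K$. So $\mathrm{fix}_\Lambda\in\{0,1,2\}$ on $\sigma G$. Applying (1) to $\Lambda$ and $\Lambda^2$ shows that the mean of $(\mathrm{fix}_\Lambda-1)^2$ on $\sigma G$ is an integer. It must be $0$ or $1$.

*Suppose the mean is $0$.* Every element of $\sigma G$ then fixes a point of $\Sigma$, and hence exactly one. By Lüroth's theorem, $\Sigma$ corresponds to a decomposition $f=F\circ h$ over $\mathbb F_q$ with $F$ indecomposable and $F(0)=h(0)=0$. We have just seen that $F$ is exceptional.

By $(*)$ and Lemma 5(a), all finite inertia groups act trivially on $\Sigma$. So $F'$ is constant, and $F$ is additive by Lemma 5(b). This contradicts our reduction.

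*Suppose the mean is $1$.* Then $\mathrm{fix}_\Lambda\in\{0,2\}$ on $\sigma G$. As it is an average of values of $\mathrm{fix}_\Omega$, it equals $\mathrm{fix}_\Omega$ there.

The fibre of $f$ over $0$ has exactly one rational point. By (2), $\mathrm{fix}_\Omega$ has mean $1$ on the corresponding coset $\gamma I_0$, so it is not constant there. Hence the inertia group $I_0$ acts nontrivially on $\Lambda$. It is therefore not contained in $K$, and it acts nontrivially on $\Sigma$.

Since $3/5>1/\sqrt3$, (R4) applies to the image of $A$ on $\Sigma$. We have $N\ge6$, because for $N\le5$ no nonidentity element of those product actions fixes more than $3/5$ of the points.

The group $T=\mathrm{Alt}(N)^l$ is the unique minimal normal subgroup of this primitive group. So it lies in $G/K$, and it is normal in $A/K$. By maximality of $K$, it is transitive on $\Lambda$. The character $\mathrm{fix}_\Lambda-1$ thus has no trivial constituent on $T$, yet it takes only the values $\pm1$ on $\gamma T$. This contradicts Lemma 9. ∎

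## 6. Proof of Theorem 1

The biadditive form of $L(M^{p^k+1})$ is
$$L\big(M(s)M(t)^{p^k}+M(s)^{p^k}M(t)\big).$$
So $L(M^{p^k+1})$ is planar on $\mathbb F_q$ exactly when $L$ and $M$ are bijective and $x^{p^k+1}$ is planar. The last condition says that $n/\gcd(n,k)$ is odd [CoM]. These conditions pass to $\mathbb F_{q^m}$ when $m$ is odd and coprime to the degrees of the roots of $L$ and $M$. Hence (b) implies (a) and (c).

Assume (c) and $q\ge9d^{13/3}$. By Lemma 4, $f$ is persistently planar. By Section 4, it is quadratic up to additive and constant terms. Proposition 10 and the previous paragraph give (b).

Finally assume (a). Applying what we have just proved over a large extension, we can write the quadratic part of $f$ as $L(M^{p^k+1})$ over that extension. Absorbing scalars and $p$-th powers into $L$, take $M$ monic and separable. Its roots are exactly the $t_0$ with $B(\cdot,t_0)=0$. So $M$ is defined over $\mathbb F_q$, and then so is $L$. Planarity passes to the subfield $\mathbb F_q$, which gives the remaining conditions in (b). ∎

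## References

[BB] C. Beierle, T. Beyne, *A degree bound for planar functions*, arXiv:2407.04570.

[BG] T. Burness, R. Guralnick, *Fixed point ratios for finite primitive groups and applications*, Adv. Math. 411 (2022); arXiv:2112.03967.

[BS] D. Bartoli, K.-U. Schmidt, *Low-degree planar polynomials over finite fields of characteristic two*, arXiv:1809.06271.

[CM] A. Cafure, G. Matera, *Improved explicit estimates on the number of solutions of equations over a finite field*, Finite Fields Appl. 12 (2006).

[CoM] R. Coulter, R. Matthews, *Planar functions and planes of Lenz–Barlotti class II*, Des. Codes Cryptogr. 10 (1997).

[CSZ] F. Caullery, K.-U. Schmidt, Y. Zhou, *Exceptional planar polynomials*, arXiv:1403.4015.

[DO] P. Dembowski, T. Ostrom, *Planes of order $n$ with collineation groups of order $n^2$*, Math. Z. 103 (1968).

[F] X. Fan, *A complete classification of exceptional polynomials over finite fields*, arXiv:2608.27255.

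[FGS] M. Fried, R. Guralnick, J. Saxl, *Schur covers and Carlitz's conjecture*, Israel J. Math. 82 (1993).

[GR] F. García-Cortés, A. Rojas-León, *Finite monodromy of some two-parameter families of exponential sums*, arXiv:2406.10385.

[GTZ] R. Guralnick, T. Tucker, M. Zieve, *Exceptional covers and bijections on rational points*, Int. Math. Res. Not. (2007).

[GZ] R. Guralnick, M. Zieve, *Polynomials with PSL(2) monodromy*, Ann. of Math. 172 (2010); arXiv:0707.1835.

[K] N. Katz, *Exponential Sums and Differential Equations*, Princeton University Press, 1990.

[KL] P. Kleidman, M. Liebeck, *The Subgroup Structure of the Finite Classical Groups*, Cambridge University Press, 1990.

[KT] N. Katz, P. H. Tiep, *Exponential Sums, Hypergeometric Sheaves, and Monodromy Groups*, Princeton University Press.

[Le] E. Leducq, *Functions which are PN on infinitely many extensions of $\mathbb F_p$, $p$ odd*, Des. Codes Cryptogr. 75 (2015).

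[RL] A. Rojas-León, *An effective criterion for finite monodromy of $\ell$-adic sheaves*, arXiv, July 2022.

[Š] O. Šuch, *Monodromy of Airy and Kloosterman sheaves*, Duke Math. J. 103 (2000).

[Z] M. Zieve, *Planar functions and perfect nonlinear monomials over finite fields*, Des. Codes Cryptogr. 75 (2015); arXiv:1301.5004.
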